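# Homogenisation of the dynamical Φ⁴₃ model with bounded measurable coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the dynamical Φ⁴₃ model, globally in time, for every bounded measurable uniformly elliptic coefficient field. The field may be non-symmetric and time-dependent. We prove that the solution and its flux are continuous under H-convergence of the coefficient. This removes both periodicity and regularity from the known homogenisation theorems, and gives homogenisation in stationary ergodic media. For periodic media we find the optimal exponent of convergence in $\mathcal C^{-\varsigma}$, $1/2<\varsigma<1$.

## 1. Introduction

### 1.1 Previous results

To our knowledge, the strongest homogenisation theorems for Φ⁴₃ are the following.

* Chen and Xu [CX, Theorems 1.2 and 5.2] prove convergence of solution and flux for symmetric, time-independent, periodic, Hölder continuous coefficients. Their error bound has an unspecified exponent. It relies on the convergence of the stochastic objects, which is deferred to a companion paper.
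* Hairer and Singh [HS] include the stochastic estimates. They allow non-symmetric, space-time periodic, regular coefficients and an oscillating coupling. They obtain a small, non-optimised polynomial rate.

For random media, Chiarini and Ruszel [CR] homogenise Gaussian fields. The nonlinear question is raised in [CX2], and Clozeau and Singh [CS] present their two-dimensional well-posedness theory as a preliminary step towards it. Chen and Yang [CY] work with merely Hölder heat kernels, but in the Da Prato–Debussche regime, which excludes Φ⁴₃.

### 1.2 Setting

Fix $\Lambda\ge1$, $T\in\mathbb N$ and $\sigma\in(\frac12,\frac23)$. For $z=(t,x)\in\mathbb R\times\mathbb T^3$ put $|z|=|t|^{1/2}+|x|$. We write $\|\cdot\|$ for the supremum norm and $\|\cdot\|_{-\varsigma}$ for the norm of $\mathcal C^{-\varsigma}=B^{-\varsigma}_{\infty,\infty}(\mathbb T^3)$.

A *coefficient* is a measurable $a:\mathbb R\times\mathbb T^3\to\mathbb R^{3\times3}$ with $|a|\le\Lambda$ and $p\cdot ap\ge\Lambda^{-1}|p|^2$. A *coupling* is a measurable $\lambda:\mathbb R\times\mathbb T^3\to[\Lambda^{-1},\Lambda]$. We take $\Lambda$ large enough that the homogenised matrices below are also coefficients.

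Let $L_a=\operatorname{div}(a\nabla)-1$. Let $K(z,y)$ be the fundamental solution of $\partial_t-L_a$, and $P_{t,s}$ its propagator, which is a contraction on $L^\infty$. Put
$$G_\mu(t,x)=C_0\mathbf 1_{t>0}\,(t\wedge1)^{-(3+\mu)/2}\exp\Big(-\frac t2-\frac{|x|^2}{C_0t}\Big),$$
with $C_0=C_0(\Lambda)$ large. The Nash–Aronson estimates [Na, Ar], after periodisation, give $\alpha=\alpha(\Lambda)\in(0,1)$ such that, for $0\le\mu\le\alpha$,
$$\begin{gathered}0\le K(z,y)\le G_0(z-y),\\ |K(z,y)-K(z',y')|\lesssim(|z-z'|+|y-y'|)^\mu\big(G_\mu(z-y)+G_\mu(z'-y')\big).\end{gathered}\tag{1.1}$$
For constant $a$ this holds for all $\mu\le1$. We compare two coefficients by
$$d(a,\tilde a)=\inf\{c\ge0:\ |K-\tilde K|(z,y)\le c\,G_1(z-y)\text{ for all }z,y\}\le1 .$$

We say that $a_n$ *H-converges* to $a$ if, for every compactly supported $g\in L^2$, the solutions $K_ng$ satisfy $K_ng\rightharpoonup Kg$ and $a_n\nabla K_ng\rightharpoonup a\nabla Kg$ weakly in $L^2$.

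Let $\xi$ be space-time white noise. Let $\xi^\delta=\varrho_\delta*\xi$ be its spatial mollification at scale $\delta\in(0,1]$, where $\varrho$ is a smooth, even, compactly supported probability density. Define
$$X=K\xi^\delta,\qquad Q(z,y)=\mathbb E[X(z)X(y)],$$
$$C_1(z)=Q(z,z),\qquad C_2(z)=2\int K(z,y)Q(z,y)^2\lambda(y)\,dy .$$
We study the mild solution $\phi=\phi^{a,\lambda,\delta}$ of
$$\partial_t\phi=L_a\phi-\lambda\big(\phi^3-(3C_1-9C_2)\phi\big)+\xi^\delta,\qquad\phi(0)=\phi_0 .\tag{1.2}$$
For $\lambda=1$ these are the counterterms of [CX, Proposition 5.1]. For constant $a$ and $\lambda$, (1.2) is the usual approximation of Φ⁴₃. Let $Z$ solve (1.2) with the $\lambda$-term removed, and let $u=\phi-Z$.

The initial data lie in a space $\mathcal D$. We treat two cases together:

* **(A)** arbitrary coefficients, with $\mathcal D=C(\mathbb T^3)$;
* **(B)** time-independent coefficients, with $\mathcal D=\mathcal C^{-\sigma}$.

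We write $Y=O_P(\mathcal E)$ if $Y/\mathcal E$ is tight, uniformly over coefficients, couplings, mollification scales and data in a bounded subset of $\mathcal D$.

### 1.3 Results

**Theorem 1 (construction).** The solution of (1.2) is global. For every $\varsigma>\sigma$ it converges in probability in $C([0,T];\mathcal C^{-\varsigma})$ as $\delta\to0$, uniformly in $a$ and $\lambda$. We call the limit $\phi^{a,\lambda,0}$. For every $p<\infty$, the moment
$$\mathbb E\sup_{0<t\le T}\big(t^{1/2}\|\phi_t-X_t\|\big)^p$$
is bounded uniformly in $a$, $\lambda$, $\delta\in[0,1]$ and all $\phi_0\in\mathcal D$.

**Theorem 2 (stability).** Let $\phi$ and $\tilde\phi$ correspond to $(a,\delta,\phi_0)$ and $(\tilde a,\tilde\delta,\tilde\phi_0)$, with $\delta,\tilde\delta\in[0,1]$ and the same $\lambda$ and $\xi$. Set $\tilde\alpha=1$ if $\tilde a$ is constant, and $\tilde\alpha=\alpha$ otherwise. For $0<\theta<\min\{\tilde\alpha,2-3\sigma\}$ put
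$$\varepsilon=\max\{d(a,\tilde a),\delta,\tilde\delta\},\qquad\mathcal E=\varepsilon^\theta+\|\phi_0-\tilde\phi_0\|_{\mathcal D}.$$
Then
$$\sup_{0\le t\le T}\|u_t-\tilde u_t\|=O_P(\mathcal E),\qquad\sup_{t_0\le t\le T}\|\phi_t-\tilde\phi_t\|_{-\varsigma}=O_P(\mathcal E).$$
The second bound holds for $t_0>0$ and $\varsigma>\frac12+\theta$. It also holds for $t_0=0$ if $\theta\le\frac1{12}$ and $\varsigma\ge\sigma+\theta$.

**Theorem 3 (homogenisation).** Let $a_n$ H-converge to $a$, with $d(a_n,a)\to0$. The latter condition is automatic if the coefficients are time-independent, or if they all agree outside a bounded time interval. Let $\lambda_n\to\lambda$ weakly-$*$, let $\delta_n\ge0$ tend to $0$ at any speed, and let $\phi_{0,n}\to\phi_0$ in $\mathcal D$. Then the following hold in probability.

1. $\phi^{a_n,\lambda_n,\delta_n}\to\phi^{a,\lambda,0}$ in $C([0,T];\mathcal C^{-\varsigma})$ for every $\varsigma>\sigma$. If $\phi_0\in\mathcal C^{-\sigma_0}$ for some $\sigma_0<\sigma$, convergence also holds in $L^\infty([0,T];\mathcal C^{-\sigma})$.
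2. For $\psi\in C_c((0,T)\times\mathbb T^3;\mathbb R^3)$, the flux $J^{a,\lambda,\delta}=\int\psi\cdot a\nabla\phi^{a,\lambda,\delta}$ has a limit $J^{a,\lambda,0}$ as $\delta\to0$, and $J^{a_n,\lambda_n,\delta_n}\to J^{a,\lambda,0}$.

**Corollary (random media).** Let $A$ be a stationary ergodic, bounded, uniformly elliptic field on $\mathbb R^3$, independent of $\xi$. Let $a_n$ be the periodic extension of $A(n\,\cdot)|_{[0,1)^3}$. Then the conclusions of Theorem 3 hold, with $a$ the constant homogenised matrix of $A$.

Indeed, $a_n$ H-converges almost surely [JKO]. The elliptic statement implies the parabolic one by Laplace transform. Now condition on $A$.

**Theorem 4 (optimal periodic rate).** Let $A$ be a coefficient that is also $1$-periodic in time, with homogenised matrix $\bar A$. Let $a_N(t,x)=A(N^2t,Nx)$ for $N\in\mathbb N$. Fix $\phi_0\in C(\mathbb T^3)$ and put $\phi^N=\phi^{a_N,1,\delta}$, with $0\le\delta\le1/N$, and $\bar\phi=\phi^{\bar A,1,0}$. For all $\varsigma\in(\frac12,1)$ and $\kappa,t_0>0$,
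$$\sup_{t\le T}\|u^N_t-\bar u_t\|=O_P(N^{-\frac12+\kappa}),\qquad\sup_{t_0\le t\le T}\|\phi^N_t-\bar\phi_t\|_{-\varsigma}=O_P(N^{\frac12-\varsigma+\kappa}).$$
The second exponent is optimal. If $A$ is symmetric, time-independent and not a.e. constant, and $\delta=0$, then for every $t>0$
$$\lim_{c\downarrow0}\ \liminf_{N\to\infty}\ \mathbb P\big(\|\phi^N_t-\bar\phi_t\|_{-\varsigma}\ge cN^{\frac12-\varsigma}\big)=1 .$$

Theorem 3 extends [CX, Theorem 1.2], unconditionally and without periodicity, continuity or symmetry. We do not treat the gPAM and KPZ equations of [CX]. We give no rate for the flux, and we do not analyse the counterterms in the detail of [HS].

### 1.4 Method

Earlier proofs expand the solution in space beyond first order, using pointwise gradient bounds on $K$. Those bounds fail for measurable coefficients. We expand in time only, and treat $\phi-X$ as the solution of a rough differential equation in $C(\mathbb T^3)$. It is driven by seven multilinear maps, whose norms can be estimated from (1.1) alone.

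Subtracting $X$ is due to Da Prato and Debussche [DD]. Operator-valued iterated integrals come from Gubinelli and Tindel [GT], and the remainder argument follows Davie [Da]. The subtraction of the divergent two-loop diagram is the usual one, as in [Ha]. For constant coefficients, bounds independent of the initial data are due to Mourrat and Weber [MW]. We obtain ours by working at the scale set by the size of the solution, as in [MoW, CG].

## 2. Linear estimates

In Sections 2–4 we work in the setting of Theorem 2 with $\delta,\tilde\delta>0$. Fix
$$\theta<\vartheta<\min\{\tilde\alpha,2-3\sigma\},\qquad\beta=\vartheta/2<\tfrac14 .$$
The number $\kappa>0$ is arbitrarily small. A superscript minus denotes a difference, as in $K^-=K-\tilde K$. The time coordinates of $y,y'$ are $r,r'$. Implicit constants depend only on $\Lambda$, $T$, $\varrho$ and the exponents.

### 2.1 Kernels

Since $|K^-|\le\min(G_0,\varepsilon G_1)$,
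$$|K^-(z,y)|\lesssim\varepsilon^\mu G_\mu(z-y),\qquad0\le\mu\le1 .\tag{2.1}$$
In particular $\|P^-_{t,s}\|\lesssim\varepsilon^\theta(t-s)^{-\beta}$ for $t-s\le T$. Interpolating the case $\mu=\vartheta$ with (1.1) gives
$$|K^-(z,y)-K^-(z',y)|\lesssim\varepsilon^\theta|z-z'|^\kappa\big(G_\vartheta(z-y)+G_\vartheta(z'-y)\big).\tag{2.2}$$

We have $X(z)=\xi(k_z)$ with $k_z=K(z,\cdot)*\varrho_\delta$. Put $\Gamma_\mu=G_\mu+G_\mu*\varrho_\delta+G_\mu*\varrho_{\tilde\delta}$. Then $k_z(y)$ satisfies the same bounds with $\Gamma$ in place of $G$: namely (1.1) with $y=y'$, (2.1) for $\mu\le\tilde\alpha$, and hence (2.2). For (2.1), write
$$k^-=K^-*\varrho_\delta+\tilde K*(\varrho_\delta-\varrho_{\tilde\delta})$$
and apply (1.1) to $\tilde K$.

We have $G_\mu(z)\lesssim e^{-t/2}(|z|\wedge1)^{-3-\mu}$, and the parabolic dimension is $5$. Hence, for $\mu,\nu\in[0,\frac12]$,
$$\int\Gamma_\mu(z-y)\Gamma_\nu(z'-y)\,dy\lesssim(|z-z'|\wedge1)^{-1-\mu-\nu}.\tag{2.3}$$
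The spatial mollifiers preserve this bound because $1+\mu+\nu<3$. It follows that, for $n=1,2$,
$$0\le KQ^n\lesssim G_n,\qquad|(KQ^n)^-|\lesssim\varepsilon^\theta G_{n+\theta}.\tag{2.4}$$

Gradients will enter only through Caccioppoli's inequality. Suppose $\partial_tg=L_ag$ for $t>s$, and $\rho\le\ell^2\le1$. Applying that inequality on balls of radius $\sqrt\rho$ gives
$$\ell^{-3}\int_{s+\rho}^{s+2\rho}\!\int_{B(x,\ell)}|\nabla g|\lesssim\rho^{1/2}\sup_{\rho/2\le t-s\le2\rho}\|g_t\|.\tag{2.5}$$
The same argument, with the Gaussian bound and a sum over dyadic $\rho$, gives for $h\le T$
$$\int_{0<t-r<h}|\nabla_zK(z,y)|\,dz\lesssim h^{1/2},\qquad\int_{0<t-r<h}|\nabla_yK(z,y)|\,dy\lesssim h^{1/2}.\tag{2.6}$$
All gradients are spatial.

### 2.2 Initial data and the Gaussian part

**Lemma 2.1.** Let $\|\phi_0\|_{\mathcal D}\le1$ and $0<t\le T$.

(a) $\|P_{t,0}\phi_0\|\lesssim t^{-\sigma/2}$, and $\|P^-_{t,0}\phi_0\|\lesssim\varepsilon^\mu t^{-(\sigma+\mu)/2}$ for $0\le\mu\le1-\sigma$.

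(b) $\|P_{t,0}\phi_0-\phi_0\|_{-\sigma-\mu}\lesssim t^{\mu/2}$ and $\|P^-_{t,0}\phi_0\|_{-\sigma-\mu}\lesssim\varepsilon^\mu$ for $0\le\mu\le\frac1{12}$.

*Proof.* (a) Case (A) follows from (2.1). In case (B), write $K_t(x,x')$ for the kernel at time lag $t$. The semigroup property gives
$$K_t(x,\cdot)=\frac2t\int_0^{t/2}\!\int K_{t-\rho}(x,x')K_\rho(x',\cdot)\,dx'\,d\rho .$$
Here $K_{t-\rho}(x,x')\lesssim G_0(t,x-x')$, so (2.6) yields $\|K_t(x,\cdot)\|_{W^{1,1}}\lesssim t^{-1/2}$. Now apply the interpolation inequality
$$|\langle\phi_0,g\rangle|\lesssim\|\phi_0\|_{-\sigma}\|g\|_{L^1}^{1-\sigma}\|g\|_{W^{1,1}}^\sigma$$
to $g=K_t(x,\cdot)$ and $g=K^-_t(x,\cdot)$, and use (2.1).

(b) Let $\psi^\ell=\ell^{-3}\psi((\cdot-x)/\ell)$, where $\ell\le1$ and $\psi$ is supported in the unit ball with $\|\psi\|_{C^1}\le1$. For $0<\varsigma<1$, the norm $\|f\|_{-\varsigma}$ is equivalent to the supremum of $\ell^\varsigma|\langle f,\psi^\ell\rangle|$. If $t\ge\ell^2$, both required bounds follow from (a).

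If $t\le\ell^2$, the weak form of the equation, (a), and (2.5) summed over dyadic $\rho$ give
$$|\langle P_{t,0}\phi_0-\phi_0,\psi^\ell\rangle|\lesssim\ell^{-1}t^{(1-\sigma)/2}.$$
This holds first for smooth $\phi_0$, and then in general by mollification. It proves the first bound. Together with (a) it also gives
$$|\langle P^-_{t,0}\phi_0,\psi^\ell\rangle|\lesssim\min\{\ell^{-1}t^{(1-\sigma)/2},\ \varepsilon^{1-\sigma}t^{-1/2}\}\le\ell^{-\sigma}\min\{1,(\varepsilon/\ell)^{\mu_0}\},$$
where $\mu_0=(1-\sigma)^2/(2-\sigma)>\frac1{12}$. ∎

Put $X^\circ_t=X_t-P_{t,0}X_0$, so that
$$\phi_t=P_{t,0}\phi_0+X^\circ_t+u_t .\tag{2.7}$$

**Lemma 2.2.** For $s\in[0,T)$ and $\varsigma>\frac12+\vartheta$, the following variables are bounded in every $L^p(\mathbb P)$, $p<\infty$:
$$\sup_{s<t\le T}(t-s)^{\frac\sigma2}\|P_{t,s}X_s\|,\qquad\varepsilon^{-\theta}\sup_{s<t\le T}(t-s)^{\frac\sigma2+\beta}\|(P_{t,s}X_s)^-\|,\qquad\varepsilon^{-\theta}\sup_{t\le T}\|(X^\circ_t)^-\|_{-\varsigma}.$$

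*Proof.* The Wiener kernel of $P_{t,s}X_s(x)$ is $k_z\mathbf 1_{r<s}$, and
$$\|\Gamma_\mu(z-\cdot)\mathbf 1_{r<s}\|_{L^2}\lesssim(t-s)^{-1/4-\mu/2}.$$
Apply Kolmogorov's criterion on $t-s\in[h,2h]$, using the size and increment bounds for $k$ and $k^-$. The two unweighted suprema over this range have $L^p$ norms $\lesssim h^{-1/4-\kappa/2}$ and $\lesssim\varepsilon^\theta h^{-1/4-\beta}$. Since $\sigma>\frac12$, we can sum over dyadic $h$.

The kernel of $X^\circ(z)$ is $k_z\mathbf 1_{r>0}$. By (2.3), the Littlewood–Paley block of $(X^\circ)^-$ at scale $\ell$ has standard deviation $\lesssim\varepsilon^\theta\ell^{-1/2-\vartheta}$. By (2.2), its increments obey the same bound multiplied by $|z-z'|^\kappa$. Apply Kolmogorov's criterion and sum over dyadic $\ell$. ∎

## 3. The seven multilinear maps

Let $I=[s,t]$ with $h=|I|\le1$. For $f\in C(\mathbb T^3)$ and bounded $g$ define
$$\hat f_r=P_{r,s}f,\qquad\mathcal Kg(y)=\int_{r'>s}K(y,y')\lambda(y')g(y')\,dy' .$$
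Since $\delta>0$, the field $X$ and its Wick powers $X^{:n:}$ are continuous. We use the following symbols.

| $\tau$ | integrand | degree $j$ | weight $\lvert\tau\rvert$ |
|---|---|---|---|
| $B_j$, $0\le j\le3$ | $X^{:3-j:}\hat f_1\cdots\hat f_j$ | $j$ | $j+1$ |
| $D_0$ | $X^{:2:}\,\mathcal KX^{:3:}-3C_2X$ | 0 | 3 |
| $D_1$ | $X^{:2:}\,\mathcal K(X^{:2:}\hat f_1)-C_2\hat f_1$ | 1 | 4 |
| $D_2$ | $X\hat f_1\,\mathcal KX^{:3:}$ | 1 | 4 |

Let $\tau_I[\psi](f_1,\dots,f_j)$ be the integral over $I\times\mathbb T^3$ of $\psi\lambda$ times the integrand. The kernel of this form is a function of $(x_1,\dots,x_j)$. It is obtained by replacing $\hat f_i$ with $K(\cdot,z_i)$, where $z_i=(s,x_i)$. We write $\|\tau_I[\psi]\|$ for the $L^1$ norm of this kernel.

Finally, $\tau_I$ denotes the $C(\mathbb T^3)$-valued multilinear map whose value at $x$ is $\tau_I[K(z,\cdot)]$, with $z=(t,x)$. We write $\|\tau_I\|$ for its operator norm. The map $B_3$ is deterministic and satisfies
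$$\|B_{3,I}\|\le\Lambda h,\qquad\|B_{3,I}^-\|\lesssim\varepsilon^\theta h^{1-\beta}.\tag{3.1}$$

### 3.1 Integral inequalities

Let $\mathfrak H=L^2(\mathbb R\times\mathbb T^3)$, and let $\|\cdot\|_{(b)}$ be the norm of $L^{10/(10-b)}(I\times\mathbb T^3)$. A family $\mathsf k_y\in\mathfrak H^{\otimes n}$ has *type $b$* if $|\mathsf k_y|$ is bounded pointwise by a constant times a sum of boundedly many tensors
$$\bigotimes_{i=1}^n\Gamma_{\mu_i}(y-v_i-\cdot),\qquad\sum_i(1+2\mu_i)=b,\quad0\le\mu_i\le\tfrac12,$$
with shifts $v_i$ independent of $y$. We write $G'_\mu$ for $G_\mu$ with a larger constant $C_0$.

**Lemma 3.1.** Let $0<b<4$. If $\mathsf k$ has type $b$ and $g$ takes values in $\mathfrak H^{\otimes m}$, $m\ge0$, then
$$\Big\|\int_{I\times\mathbb T^3}g(y)\otimes\mathsf k_y\,dy\Big\|_{\mathfrak H^{\otimes(m+n)}}\lesssim\|g\|_{(b)}.\tag{3.2}$$
If $\mu,\nu\ge0$ and $\omega=1-\frac b4-\frac{\mu+\nu}2>0$, then
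$$\|G_\mu(z-y)\,G_\nu(y-z_1)\|_{(b)}\lesssim h^\omega G'_0(z-z_1),\tag{3.3}$$
$$\|G_\mu(z-y)\,(r-s)^{-\nu/2}\|_{(b)}\lesssim h^\omega .\tag{3.4}$$
The norms are taken in $y$, and these bounds hold for any value of $C_0$.

*Proof.* For (3.2), treat each majorising tensor separately. By (2.3), the squared norm is at most a constant times
$$\iint\|g(y)\|\,\|g(y')\|\,|y-y'|^{-b}\,dy\,dy' .$$
Since $|y|^{-b}\in L^{5/b,\infty}$, the weak Young inequality gives (3.2).

On the half of $I$ adjacent to $t$, the product in (3.3) is at most a constant times $h^{-\nu/2}G_0'(z-z_1)G'_\mu(z-y)$. At time lag $\rho$, the spatial $L^{10/(10-b)}$ norm of $G'_\mu$ is $\lesssim\rho^{-\mu/2-3b/20}$. Hence $\|G'_\mu(z-\cdot)\|_{(b)}\lesssim h^{1-b/4-\mu/2}$. The other half of $I$ is symmetric, which proves (3.3). Integrating (3.3) in $x_1$ and using Minkowski's inequality gives (3.4). ∎

### 3.2 Stochastic estimates

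The next estimate requires no regularity of $\psi$.

**Proposition 3.2.** Let $\tau\ne B_3$ and $p<\infty$. Let $\psi$ be deterministic with $|\psi|\le G_\mu(z-\cdot)$. If $\mu+\kappa<\frac12$, then
$$\big\|\,\|\tau_I[\psi]\|\,\big\|_{L^p(\mathbb P)}\lesssim h^{\frac{|\tau|}4-\frac{\mu+\kappa}2}.$$
If $\mu+\vartheta+\kappa<\frac12$, then
$$\big\|\,\|\tau_I[\psi]-\tilde\tau_I[\psi]\|\,\big\|_{L^p(\mathbb P)}\lesssim\varepsilon^\theta h^{\frac{|\tau|}4-\frac{\mu+\vartheta+\kappa}2}.$$

*Proof.* Expand the $D_i$ by Wick's formula
$$X^{:m:}(y)X^{:m':}(y')=\sum_nn!\binom mn\binom{m'}nQ(y,y')^n\,{:}X(y)^{m-n}X(y')^{m'-n}{:}\,.$$
By Minkowski's inequality and hypercontractivity, it suffices to bound the Hilbert norm of each unsymmetrised Wiener kernel and then integrate in $x_1,\dots,x_j$. We use (3.2) throughout, and the fact that $G_0'$ has bounded spatial integrals.

In Steps 1–3 we record the exponents for $\mu=0$. The index $\mu$ enters exactly one application of (3.3) or (3.4), where it costs $h^{-\mu/2}$.

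*Step 1: the maps $B_j$.* For $B_0$, (3.4) with $b=3$ gives $h^{1/4}$. For $B_1$, (3.3) with $b=2$ gives $h^{1/2}$. For $B_2$, use
$$G_\nu(y-z_1)G_{\nu'}(y-z_2)\lesssim\Theta(x_1-x_2)\,G'_{\nu+\nu'+1/2}(y-z_1),\qquad\Theta(x)=\sup_{0<\rho\le h}\rho^{1/4}G'_0(\rho,x).$$
Here $\Theta(x)\lesssim|x|^{-5/2}e^{-|x|^2/(Ch)}$, so $\int\Theta\lesssim h^{1/4}$. Then (3.3) with $b=1$ and $\nu=\frac12$ gives a further $h^{1/2}$, for a total of $h^{3/4}$.

*Step 2: no contraction ($n=0$).* Apply (3.2) first in the inner variable $y'$ and then in $y$.

For $D_0$ and $D_2$, the inner integral has norm $\lesssim h^{1/4}$, by (3.4) with $b=3$. For $D_0$ the outer integral gives $h^{1/2}$, by (3.4) with $b=2$. For $D_2$ it gives $h^{3/4}$, by (3.3) with $b=1$.

For $D_1$, the inner integral has norm $\lesssim h^{1/2}G_0'(y-z_1)$, by (3.3) with $b=2$. The same inequality gives another $h^{1/2}$ for the outer integral.

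*Step 3: one contraction ($n=1$).* Substitute $y'=y-v$ and use Minkowski's inequality in $v$. By (2.4), $KQ\lesssim G_1(v)$, whose integral over time lags at most $h$ is $\lesssim h^{1/2}$.

For fixed $v$, the remaining noise factors of $D_0$ have type $3$, and (3.4) gives $h^{1/4}$. Those of $D_1$ and $D_2$ have type $2$, and (3.3) gives $h^{1/2}$. For $D_1$ we apply (3.3) with $z_1+v$ in place of $z_1$.

Thus every term in Steps 1–3 is bounded by $h^{|\tau|/4-\mu/2}$.

*Step 4: differences of these terms.* Telescope so that exactly one factor $K$, $KQ$ or $k$ is replaced by its difference. By (2.1) and (2.4), this yields a factor $\varepsilon^\theta$. It also either raises the index of one $G$ by at most $\vartheta$, or raises one type by at most $2\vartheta$. In both cases, one of the exponents above decreases by at most $\vartheta/2$.

Each of those exponents is at least $\frac14$, and $(\mu+\vartheta)/2<\frac14$. Hence all the integrals still converge, and Lemma 3.1 still applies.

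*Step 5: two contractions ($n=2$).* Put
$$S(y,y')=2K(y,y')Q(y,y')^2\lambda(y'),\qquad c^s(y)=\int_{r'<s}S(y,y')\,dy' .$$
Together with the counterterms, the remaining parts of $D_0$ and $D_1$ are $3\mathcal S(X)$ and $\mathcal S(K(\cdot,z_1))$, where
$$\mathcal S(g)=\int_{I\times\mathbb T^3}\psi(y)\lambda(y)\Big\{\int_{r'>s}S(y,y')\big(g(y')-g(y)\big)dy'-c^s(y)g(y)\Big\}dy .$$
By (2.4), $S\lesssim G_2$ and $c^s(y)\lesssim(r-s)^{-\kappa/2}$. At time lag $\rho$, the spatial integral of $G_2(v)|v|^\kappa$ is $\lesssim\rho^{-1+\kappa/2}$, which is integrable at $0$.

Take $g=X$. For fixed $v$, the family $|v|^{-\kappa}(k_{y-v}-k_y)$ has type $1+2\kappa$. Use (3.4) with $b=1+2\kappa$ for the first term in braces, and with $b=1$, $\nu=\kappa$ for the second. Both give $h^{3/4-(\mu+\kappa)/2}$.

Take $g=K(\cdot,z_1)$. By (1.1),
$$\int|g(y')-g(y)|\,dx_1\lesssim|y-y'|^\kappa(r'-s)^{-\kappa/2}.$$
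The $L^1(dx_1)$ norm of the braces is therefore at most a constant times
$$\int_s^r(r-r')^{-1+\kappa/2}(r'-s)^{-\kappa/2}dr'+(r-s)^{-\kappa/2}\lesssim(r-s)^{-\kappa/2}.$$
Integration against $G_\mu(z-y)$ gives $h^{1-(\mu+\kappa)/2}$.

For the difference, write the difference of the inner integrands as
$$S^-(y,y')\big(\tilde g(y')-\tilde g(y)\big)+S(y,y')\big(g^-(y')-g^-(y)\big).$$
In the first term, use (2.4) and the increment bound for $\tilde k$ or $\tilde K$ with exponent $\vartheta\le\tilde\alpha$. In the second, use (2.2).

The resulting weights are $\varepsilon^\theta G_{2+\theta}(v)|v|^\vartheta$ and $\varepsilon^\theta G_2(v)|v|^\kappa$. For $\kappa\le\vartheta-\theta$, both have spatial integral $\lesssim\varepsilon^\theta\rho^{-1+\kappa/2}$. The two computations above then apply with type $1+2\vartheta$, respectively with $(r'-s)^{-\vartheta/2}$.

Finally, $(c^sg)^-=(c^s)^-\tilde g+c^sg^-$, and $|(c^s)^-(y)|\lesssim\varepsilon^\theta(r-s)^{-\theta/2}$. These two terms are bounded as before, with an extra factor of at most $\varepsilon^\theta h^{-\vartheta/2}$. ∎

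Fix $\gamma\in(\frac29,\frac14)$ so close to $\frac14$ that
$$5\gamma-\beta>1,\qquad\gamma_*:=4\gamma-\tfrac32\sigma>\beta .\tag{3.5}$$
This is possible because $\vartheta<2-3\sigma<\frac12$. In the following definitions, the suprema run over $\tau\neq B_3$ and over dyadic intervals $I=[i2^{-n},(i+1)2^{-n}]\subset[0,T]$ with $n\ge0$:
$$M_0=1+\sup\frac{\|\tau_I\|+\|\tilde\tau_I\|}{|I|^{\gamma|\tau|}},\qquad\Delta_0=\sup\frac{\|\tau_I^-\|}{|I|^{\gamma|\tau|-\beta}},\qquad M_\zeta=\|\zeta\|+\sup\frac{\|\tau_I[\zeta]\|}{|I|^{\gamma|\tau|}}.$$
Here $\zeta$ is any bounded deterministic function.

**Corollary 3.3.** In every $L^p(\mathbb P)$, $p<\infty$, we have $M_0\lesssim1$, $\Delta_0\lesssim\varepsilon^\theta$ and $M_\zeta\lesssim\|\zeta\|$.

*Proof.* Let $z'=(t,x')$. By (1.1), $|x-x'|^{-\kappa}(K(z,\cdot)-K(z',\cdot))$ is a sum of two functions to which Proposition 3.2 applies with $\mu=\kappa$. Kolmogorov's criterion for the $L^1$-valued process $x\mapsto\tau_I[K(z,\cdot)]$ then bounds $\|\tau_I\|$ in $L^p$ by $Ch^{|\tau|/4-\kappa}$.

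The value of $\tau_I^-$ at $x$ is
$$\tau_I[K^-(z,\cdot)]+(\tau_I-\tilde\tau_I)[\tilde K(z,\cdot)].$$
For the first term, use (2.1), (2.2) and the first bound of the proposition with $\mu=\vartheta$. For the second, use the second bound with $\mu=\kappa$. Kolmogorov's criterion gives $C\varepsilon^\theta h^{|\tau|/4-\beta-\kappa}$.

Since $\int G_0(z-y)\,dx\gtrsim1$ for $y\in[s,t)\times\mathbb T^3$, the function $\zeta$ is there an average over $x$ of functions bounded by $C\|\zeta\|G_0(z-\cdot)$. So $\|\tau_I[\zeta]\|$ is bounded in $L^p$ by $C\|\zeta\|h^{|\tau|/4-\kappa}$.

There are $T/h$ dyadic intervals of length $h$. Choose $\kappa<\frac14-\gamma$ and sum the $p$-th moments, with $p$ large. ∎

## 4. Pathwise estimates

Let $H_t=P_{t,0}(\phi_0-X_0)$ and $w=\phi-X=H+u$. Equation (1.2) reads
$$u_t=\int_0^tP_{t,r}F(w)_r\,dr,\qquad F(w)=-\lambda\big(X^{:3:}+3X^{:2:}w+3Xw^2+w^3+9C_2(X+w)\big).$$
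Define
$$M=M_0+\sup_{t\le T}t^{\sigma/2}(\|H_t\|+\|\tilde H_t\|),\qquad\Delta=\varepsilon^\theta+\Delta_0+\sup_{t\le T}t^{\sigma/2+\beta}\|H_t^-\| .$$
Note that $\theta<2-3\sigma<1-\sigma$. Lemmas 2.1 and 2.2 and Corollary 3.3 therefore give
$$\|M\|_{L^p(\mathbb P)}\lesssim1,\qquad\|\Delta\|_{L^p(\mathbb P)}\lesssim\mathcal E,\tag{4.1}$$
for data in a bounded set.

The polynomial $F$ has bounded coefficients on $[0,T]$, and $3\sigma/2<1$. The usual contraction argument thus gives a unique continuous $u$ with $u_0=0$, defined until $\|u_t\|$ blows up.

### 4.1 One time step

Evaluate every multilinear map on the diagonal, and set
$$\Xi_I=-B_0-3B_1-3B_2-B_3+3D_0+9D_1+6D_2,$$
$$W_I=w_t-P_{t,s}w_s,\qquad\mathcal R_I=W_I-\Xi_I(w_s).$$
Define $\Xi_I[\psi]$ in the same way.

Split $I$ at its midpoint $m$ into $I'=[s,m]$ and $I''=[m,t]$, and mark the corresponding objects with primes. The semigroup property gives
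$$\begin{aligned}
B_j(f)&=P''B_j'(f)+B_j''(P'f),\\
D_0&=P''D_0'+D_0''+B_1''(B_0'),\\
D_1(f)&=P''D_1'(f)+D_1''(P'f)+B_1''(B_1'f),\\
D_2(f)&=P''D_2'(f)+D_2''(P'f)+B_2''(P'f,B_0').
\end{aligned}$$
Therefore
$$\Xi_I(f)=P''\Xi'(f)+\Xi''\big(P'f+\Xi'(f)\big)-E_I(f),\tag{4.2}$$
where
$$E_I(f)=\Xi''\big(P'f+\Xi'(f)\big)-\Xi''(P'f)-3B_1''(B_0')-9B_1''(B_1'f)-6B_2''(P'f,B_0').$$

Expand the difference of the first two terms of $E_I$ by multilinearity. Each resulting term is a map $\tau''$ whose arguments are $P'f$ or maps $\tau'(f)$, with at least one argument of the second kind. The only terms of total weight at most $4$ are
$$B_1''(B_0'),\qquad B_1''(B_1'f),\qquad B_2''(P'f,B_0').$$
Their coefficients are $3$, $9$ and $6$, so they cancel. **Every term of $E_I$ thus has total weight at least $5$.**

Let $I$ be dyadic, $R\ge M_0^3$ and $R^2|I|\le1$. Put $\eta_I=(R^2|I|)^\gamma$. For $\tau\ne B_3$ we have $j-1-2\gamma|\tau|\le-\frac13$, and hence
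$$\|\tau_I\|\le M_0R^{-1/3}\,R^{1-j}\eta_I^{|\tau|}\le R^{1-j}\eta_I^{|\tau|}.\tag{4.3}$$
Also $\|B_{3,I}\|\le\Lambda R^{-2}\eta_I^4$. For $\|f\|\le2R$, the Fréchet derivatives of order $n=0,1,2$ therefore satisfy
$$\|\partial^n\Xi_I(f)\|\lesssim R^{1-n}\eta_I,\qquad\|\partial^nE_I(f)\|\lesssim R^{1-n}\eta_I^5.\tag{4.4}$$
By telescoping, $\Xi_I^-$ and $E_I^-$ satisfy (4.4) with an extra factor $\Delta|I|^{-\beta}$.

**Lemma 4.1.** There is a deterministic $c_0\in(0,\frac1{3\Lambda}]$ with the following property. Let $J$ be dyadic, $R\ge M_0^3$, $R^2|J|\le c_0$ and $\sup_J\|w\|\le R$. Then
$$\|\mathcal R_J\|\lesssim R\eta_J^5.$$
If also $\sup_J\|\tilde w\|\le R$, then
$$\|\mathcal R_J^-\|\lesssim\eta_J^5\big(R\Delta|J|^{-\beta}+\sup_J\|w^-\|\big).$$

*Proof.* Let $I\subset J$ be dyadic. For small $c_0$, the function $w_m-\mathcal R'=P'w_s+\Xi'(w_s)$ has norm at most $2R$. By (4.2),
$$\mathcal R_I=\mathcal R''+(P''+U)\mathcal R'+E_I(w_s),\qquad U=\int_0^1\partial\Xi''(w_m-\rho\mathcal R')\,d\rho,\tag{4.5}$$
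and $\|U\|\lesssim\eta_I$. Let $m_n$ be the maximum of $\|\mathcal R_I\|$ over dyadic $I\subset J$ of length $2^{-n}|J|$. Then
$$m_n\le q\,m_{n+1}+CR\eta_J^5\,2^{-5\gamma n},\qquad q=2+Cc_0^\gamma .$$
By (3.5), we can choose $c_0$ so that $q<2^{5\gamma-\beta}<4$.

On $I$ we have $w_r=P_{r,s}w_s+O(|I|)$, and the double integrals in the $D_i$ are $O(|I|^2)$. So $W_I$ and $\Xi_I(w_s)$ both equal
$$\int_IP_{t,r}F(P_{r,s}w_s)\,dr+O(|I|^2).$$
These last constants are random and depend on $\delta$. We use them only to conclude that $m_n=O(4^{-n})$, and hence $q^nm_n\to0$. Iterating the recursion now proves the first bound.

For the second bound, put $V=\sup_J\|w^-\|$. By (4.4), $\|(w_m-\mathcal R')^-\|\lesssim R\Delta|I|^{-\beta}+V$. It follows that
$$\|(P''+U)^-\|\lesssim\Delta|I|^{-\beta}+V/R .$$
Subtract the two versions of (4.5), and use the first bound for $\tilde{\mathcal R}'$. This gives
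$$\|\mathcal R_I^-\|\le\|\mathcal R_{I''}^-\|+(q-1)\|\mathcal R_{I'}^-\|+C\eta_I^5\big(R\Delta|I|^{-\beta}+V\big).$$
Since $q<2^{5\gamma-\beta}$, the same iteration applies. ∎

### 4.2 A bound independent of the initial data

**Lemma 4.2.** The solution exists on $[0,T]$, and $\|w_t\|\le A_0(t^{-1/2}+M_0^3)$ for a deterministic constant $A_0$.

*Proof.* Suppose $\|f\|\le R'$ and $3\Lambda hR'^2\le1$. Then $x\mapsto x-h\lambda x^3$ is increasing on $[-R',R']$. Hence
$$\|P_{t,s}f-B_{3,I}(f)\|=\Big\|\frac1h\int_s^tP_{t,r}\big(\hat f_r-h\lambda\hat f_r^3\big)dr\Big\|\le R'-\Lambda^{-1}hR'^3 .$$
If $I$ satisfies the hypotheses of Lemma 4.1 and $\|w_s\|\le R'\le R$, then (4.3) gives
$$\|w_t\|\le R'-\Lambda^{-1}|I|R'^3+CR\big(M_0R^{-1/3}\eta_I+\eta_I^5\big).\tag{4.6}$$

Let $c_1\le c_0$, and choose a dyadic $h$ with $c_1/2<R^2h\le c_1$. Suppose that $t>2h$ and $\|w\|\le R$ on $[t-2h,t]$. Apply (4.6) with $R'=R$ to the last dyadic interval of length $h$ ending no later than $t$.

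The remaining time up to $t$ is exhausted by consecutive dyadic intervals of distinct smaller lengths. On each, apply (4.6) with $R'$ equal to the norm of $w$ at its left endpoint. Summing, and using continuity, we obtain
$$\|w_t\|\le R\Big(1-\frac{c_1}{2\Lambda}+CM_0R^{-1/3}+Cc_1^{5\gamma}\Big).$$
Since $5\gamma>1$, we can fix $c_1$ and then $C_*\ge1$ so that
$$\|w_t\|\le(1-c_2)R\quad\text{whenever }R\ge C_*M_0^3,\qquad c_2=\frac{c_1}{4\Lambda}.\tag{4.7}$$

Put $b(t)=A_0(t^{-1/2}+M_0^3)$ with $A_0\ge C_*$. Since $\sigma<1$, we have $\|w_t\|<b(t)$ for small $t$. Suppose equality first occurs at time $t$, and take $R=(1+c_2)b(t)$.

Then $2h\le2c_1A_0^{-2}t$. If $A_0$ is large, it follows that $t>2h$ and $\|w\|\le b\le R$ on $[t-2h,t]$. Now (4.7) gives $\|w_t\|\le(1-c_2^2)b(t)$, a contradiction. This proves the bound and excludes blow-up. ∎

### 4.3 Stability

Below, $C(\cdot)$ denotes a deterministic increasing function.

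**Proposition 4.3.** We have $\sup_{t\le T}\|u_t\|\le C(M)$ and $\sup_{t\le T}\|u_t^-\|\le C(M)\Delta$.

*Proof.* Let $I$ be dyadic, with length $h$ and left endpoint at least $h$. Suppose $\|w_r\|\le Ar^{-\sigma/2}$ on $I$, where $A\ge M^3$. Lemma 4.1 applies with $R=Ah^{-\sigma/2}$ as soon as $h\le h_0$, for some dyadic $h_0=h_0(A)$.

For all seven symbols, $\gamma|\tau|-j\sigma/2\ge\gamma_*$. Moreover $R\eta_I^5\le R^3h\le A^3h^{\gamma_*}$. Hence
$$\|W_I\|\le C(A)h^{\gamma_*}.\tag{4.8}$$
If $\tilde w$ satisfies the same assumption, the difference bounds similarly give
$$\begin{aligned}\|W_I^-\|&\le C(A)h^{\gamma_*}\big(\Delta h^{-\beta}+h^{\sigma/2}\sup_I\|w^-\|\big)\\&\le2C(A)h^{\gamma_*}\big(\Delta h^{-\beta}+\sup_I\|u^-\|\big).\end{aligned}\tag{4.9}$$

Let $\mathcal W(t)$ be the family of maximal dyadic intervals $I\subset(0,t)$ with $|I|\le h_0$ and $\operatorname{dist}(I,\{0,t\})\ge|I|$. These intervals tile $(0,t)$. There are at most four of each length below $h_0$, and at most $T/h_0$ of length $h_0$. Writing $t_I$ for the right endpoint of $I$, Duhamel's formula becomes
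$$u_t=\sum_{I\in\mathcal W(t)}P_{t,t_I}W_I .\tag{4.10}$$

As long as $t\le1$ and $\sup_{[0,t]}\|u\|\le1$, we may take $A=2M^3$. If also $t\le h_0$, then (4.8) and (4.10) give $\|u_t\|\le C(M)t^{\gamma_*}$. By continuity, $\|u\|\le1$ up to a positive time depending only on $M$. After that time, Lemma 4.2 applies. This proves the first claim.

Consequently, (4.8) and (4.9) hold throughout $(0,T]$, for both solutions, with $A=C(M)$. Subtract the two versions of (4.10). Since $t-t_I\ge|I|$, we have $\|P^-_{t,t_I}\|\lesssim\Delta|I|^{-\beta}$. Thus
$$\|u_t^-\|\le C(M)\sum_{I\in\mathcal W(t)}\big(\Delta|I|^{\gamma_*-\beta}+|I|^{\gamma_*}\sup_I\|u^-\|\big).$$
Put $V=\sup_{t\le T}e^{-Lt}\|u_t^-\|$. Since $\gamma_*>\beta$,
$$V\le C(M)\Delta+C(M)\,V\sum_{n\ge0}2^{-n\gamma_*}e^{-L2^{-n}}.$$
The last sum tends to $0$ as $L\to\infty$. Choosing $L=L(M)$ large proves the second claim. ∎

## 5. Proofs of the theorems

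### Theorems 1 and 2

Let $\delta,\tilde\delta>0$. The bound on $u^-$ follows from Proposition 4.3 and (4.1). The bounds on $\phi^-$ then follow from (2.7) and Lemmas 2.1 and 2.2, with $\vartheta$ close to $\theta$.

Taking $a=\tilde a$ and $\phi_0=\tilde\phi_0$ shows that $u$ and $\phi$ are Cauchy in probability as $\delta\to0$, uniformly in $a$ and $\lambda$. The estimates pass to the limit. The moment bound follows from Lemma 4.2, Corollary 3.3 and Fatou's lemma, since $M_0$ does not depend on the initial data. ∎

### Theorem 3

*The condition $d(a_n,a)\to0$.* By (1.1), the kernels $K_n$ are locally equicontinuous on $\{t>r\}$. H-convergence identifies every limit point as $K$. So $K_n\to K$ locally uniformly there.

The ratio $|K_n-K|/G_1$ is at most $\rho^{1/2}$ for time lags below $\rho$. It is $\lesssim e^{-1/(2\rho)}$ for lags above $1/\rho$, because $K_n,K\lesssim e^{-(t-r)}$ there. Under either stated assumption, the supremum over the remaining lags reduces to a supremum over a compact set. Hence $d(a_n,a)\to0$.

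*Solutions.* By (2.7) and Lemmas 2.1 and 2.2, it suffices to show that $u_n\to u$ uniformly, in probability. For the endpoint statement, apply Lemma 2.1(b) to $\phi_{0,n}-\phi_0$ with $\mu=0$, and to $\phi_0$ with $\sigma_0$ in place of $\sigma$. We may assume $\sigma_0>\frac12$.

Theorem 2 is uniform in the coupling. It therefore suffices to treat the case where $a$, $\phi_0$ and $\delta>0$ are fixed and only $\lambda_n$ varies. Fix a realisation of the noise. Then $M$ is bounded in $n$, so $u_n$ is uniformly bounded by Proposition 4.3. Also $C_{2,n}\to C_2$ pointwise and boundedly. Hence
$$r^{3\sigma/2}\big(F_n(w)-F(w)\big)\to0\quad\text{weakly-}*\text{ in }L^\infty .$$
By (1.1), the functions $K(z,y)r^{-3\sigma/2}\mathbf 1_{r>0}$, with $z\in[0,T]\times\mathbb T^3$, form a compact subset of $L^1(dy)$. Thus $\int_0^tP_{t,r}(F_n(w)-F(w))_r\,dr\to0$ uniformly. It follows that
$$\|u_{n,t}-u_t\|\le o(1)+C\int_0^tr^{-\sigma}\|u_{n,r}-u_r\|\,dr,$$
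and Gronwall's inequality gives the convergence.

*A bound on the nonlinearity.* Let $\delta>0$. Let $\zeta$ be bounded, deterministic and supported in $[t_0,T]\times\mathbb T^3$, with $t_0>0$ dyadic. We claim that
$$\Big|\int\zeta F(w)\Big|\le C(M,t_0)M_\zeta=O_P(\|\zeta\|).\tag{5.1}$$

Identity (4.2) remains valid when the outermost kernel is replaced by $\zeta$, with $\Xi'[\zeta]$ in place of $P''\Xi'$. Thus $Y_I=\Xi_I[\zeta](w_s)$ satisfies
$$Y_{I'}+Y_{I''}-Y_I=\Xi''[\zeta](w_m)-\Xi''[\zeta](w_m-\mathcal R')+E_I[\zeta](w_s).$$
By Lemmas 4.1 and 4.2, this is bounded by $C(M,t_0)M_\zeta|I|^{5\gamma}$, for dyadic $I\subset[t_0,T]$ below a length depending only on $M$ and $t_0$. For such $I$ we also have $|Y_I|\le C(M,t_0)M_\zeta$.

As in Lemma 4.1, $Y_I=\int_{I\times\mathbb T^3}\zeta F(w)+O(|I|^2)$. So the sums of $Y_I$ over dyadic partitions converge to $\int\zeta F(w)$. Since $5\gamma>1$, telescoping these sums proves (5.1).

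*Fluxes.* First suppose that all $\delta_n>0$. For $\delta>0$, $\phi$ is a variational solution in $L^2_{\rm loc}((0,T];H^1)$, so the flux $J$ is well defined. For small dyadic $h$ set
$$\phi^h_t=P_{t,s}\phi_s\quad\text{for }t\in(s,s+h],\ s\in h\mathbb N,\qquad J_h=\int\psi\cdot a\nabla\phi^h .$$
Duhamel's formula and duality give
$$J-J_h=\xi(\varrho_\delta*\zeta)+\int\zeta F(w),$$
where, for $r\in(s,s+h]$,
$$\zeta(y)=\int_{r<t<s+h}\psi(z)\cdot a(z)\nabla_zK(z,y)\,dz .$$
By (2.6), $\|\zeta\|\lesssim h^{1/2}\|\psi\|$. For small $h$, $\zeta$ vanishes on a fixed neighbourhood of time $0$. So (5.1) yields
$$J-J_h=O_P(h^{1/2}),\tag{5.2}$$
uniformly in $a$, $\lambda$ and $\delta$.

Now fix $h$ and a grid point $s>0$. By Lemmas 2.1 and 2.2 and the convergence of $u_n$, the functions $g_n(t)=P^n_{t,s}\phi^n_s$ converge in probability, locally uniformly on $(s,s+h]\times\mathbb T^3$. Their limit $g$ solves $\partial_tg=L_ag$ and depends only on $(a,\lambda,\phi_0)$ and $\xi$.

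Moreover $\|g_n(t)\|\le O_P(1)(t-s)^{-\sigma/2}$. By (2.5), the times in $(s,s+\rho)$ contribute $O_P(\rho^{(1-\sigma)/2})$ to $J_h^n$.

For the remaining times, take a smooth cutoff $\chi(t)$ that vanishes near $s$ and equals $1$ after $s+\rho$. Then $\chi g_n=K_n(\chi'g_n)$. Along almost surely convergent subsequences, $\chi'g_n\to\chi'g$ in $L^2$. The energy estimate and H-convergence now give $a_n\nabla(\chi g_n)\rightharpoonup a\nabla(\chi g)$.

Hence $J_h^n$ converges in probability, to a limit that does not depend on the approximating sequence. By (5.2), the same is true of $J^n$. The sequence with $(a_n,\lambda_n,\phi_{0,n})=(a,\lambda,\phi_0)$ defines $J^{a,\lambda,0}$. The case where some $\delta_n=0$ follows by a diagonal argument. ∎

### Theorem 4

Geng and Shen [GS, Theorem 1.1] prove the following for scalar equations with bounded measurable, uniformly elliptic, space-time periodic coefficients. The fundamental solutions on $\mathbb R^3$ of $\partial_t-\operatorname{div}(a_N\nabla)$ and $\partial_t-\operatorname{div}(\bar A\nabla)$ differ by at most
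$$CN^{-1}(t-r)^{-2}\exp\big(-c|x-x'|^2/(t-r)\big),$$
with $C,c>0$ depending only on $\Lambda$.

Periodising and multiplying by $e^{-(t-r)}$ gives $d(a_N,\bar A)\lesssim1/N$, as $C_0$ is large. The upper bounds follow from Theorem 2 in case (A), with $\tilde\alpha=1$ and $\sigma$ close to $\frac12$.

For the lower bound, note that a symmetric coefficient is determined almost everywhere by its quadratic form. So the heat semigroups of $A$ and $\bar A$ on $L^2(\mathbb R^3)$ differ. Choose $\psi\in C_c^\infty(\mathbb R^3)$ such that
$$g_r=\big(e^{r\operatorname{div}A\nabla}-e^{r\operatorname{div}\bar A\nabla}\big)\psi$$
is not identically zero. Let $\psi_N$ be the periodisation of $N^3\psi(N\,\cdot)$.

By Itô's isometry and scaling, the centred Gaussian variable $\langle X^{\circ,N}_t-\bar X^\circ_t,\psi_N\rangle$ has variance
$$N\int_0^{N^2t}e^{-2r/N^2}\int_{[-N/2,N/2]^3}\Big|\sum_{m\in\mathbb Z^3}g_r(x+Nm)\Big|^2dx\,dr .$$
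By the Gaussian decay of $g_r$ and Fatou's lemma, this is at least $cN$ for large $N$. Since $|\langle f,\psi_N\rangle|\lesssim N^\varsigma\|f\|_{-\varsigma}$, we obtain
$$\|X^{\circ,N}_t-\bar X^\circ_t\|_{-\varsigma}\ge c'N^{1/2-\varsigma}|\mathcal N_N|,$$
where $\mathcal N_N$ is a standard normal variable.

The differences of the other two terms in (2.7) are $O_P(N^{-1/2+\kappa})$ in the supremum norm, by (2.1) and the first upper bound. Since $\varsigma<1$, they are negligible for small $\kappa$. ∎
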